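\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem*{thmnn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\M{\mathbf{M}}
\def\Ra{\mathsf{R}}
\def\Pr{\mathsf{P}}
\def\ol{\overline}

\begin{document}

\title{Homeomorphism types of locally connected quadratic Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the locally connected Julia sets of quadratic polynomials up to homeomorphism. The complete invariant is a finite or infinite word, read from the successive renormalizations and shortened by two explicit rules, together with a terminal symbol. The hyperbolic case is due to Duchesne and Tarocchi. Our theorem covers in addition the Siegel, Misiurewicz, non-renormalizable and infinitely renormalizable cases.
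\end{abstract}

\maketitle

\section{Introduction}

The {\it tuning} of quadratic polynomials goes back to Douady and Hubbard \cite{DH2}, who used it to account for the small copies of the Mandelbrot set $\M$. Let $a$ be the center of a hyperbolic component and let $b\in\M$. The filled Julia set of the tuned parameter $a*b$ arises from that of $a$ by inserting the filled Julia set of $b$ in place of every bounded Fatou component. The dynamics remembers all the factors of a tuning, but the underlying topological space forgets some of them. The problem treated here is to say exactly what is left: when are the Julia sets of $z^2+c$ and $z^2+c'$ homeomorphic, no conjugacy being required?

For hyperbolic parameters this was recently answered in \cite{DT}.

\begin{thm}[Duchesne--Tarocchi]
Every connected hyperbolic quadratic Julia set is obtained by tuning finitely many rabbits and spaces called UFOs. Once the superfluous factors are removed, the sequence of their homeomorphism types is a complete invariant.
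\end{thm}

Many other Julia sets are locally connected. This holds for at most finitely renormalizable maps with only repelling cycles (Yoccoz, see \cite{Mi3}), for all real parameters in $\M$ \cite{LS}, and for almost every Siegel parameter on the main cardioid \cite{PZ}. To our knowledge only particular cases had been identified topologically. The main tool was the uniqueness of the Wa\.zewski dendrites, in which every order of branching that occurs is dense in every arc \cite{CD}. The Julia set of $z^2+i$ is an example (see \cite{DM}).

We settle the problem for all locally connected quadratic Julia sets. Three difficulties do not appear in the hyperbolic case. A dendrite has no circles from which the factors could be read, and more factors become invisible. An infinitely renormalizable map has no innermost factor from which to start an induction. Finally, at the tips of small Mandelbrot sets the critical point creates a new kind of branch point. We handle all three by reducing the problem to a single arc, the {\it spine} $[\beta,-\beta]$. The use of the spine and of its preimages is classical, see \cite{Do,Za}. From \cite{DT} we take the description of irreducible primitive Julia sets, and the second reduction rule below is their Proposition~G. Our argument also gives another proof of their classification.

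\subsection{Definition of the invariant}

Let $f_c(z)=z^2+c$, with filled Julia set $K_c$ and Julia set $J_c$. We always assume that $J_c$ is locally connected. The {\it order} of $z\in J_c$ is the number of components of $J_c\setminus\{z\}$. A {\it cut point} has order at least $2$ and a {\it branch point} has order at least $3$.

If $f_c$ has an attracting or parabolic cycle, we replace $c$ by the center of the hyperbolic component which contains $c$ or has $c$ as its root. This does not change $J_c$ up to homeomorphism. A center $a\ne0$ is {\it irreducible} if it is not a tuning of two centers different from $0$. Put $c_0=c$ and write $c_{k-1}=a_k*c_k$, with $a_k$ irreducible, for as long as possible. If the process does not stop, then $J_c$ is a dendrite. If it stops at a parameter $b$, there are three possibilities: $b=0$, or $f_b$ has a fixed Siegel disk, or $J_b$ is a dendrite.

We attach a letter $w_k$ and a set $S(w_k)$ to each $a_k$.
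\begin{itemize}
\item If $a_k$ is the center of a $p/q$-satellite of the main cardioid (a {\it rabbit}), then $w_k=\Ra_q$ and $S(w_k)=\{q\}\setminus\{2\}$.
\item Otherwise $a_k$ is primitive. Then $w_k=\Pr_S$ and $S(w_k)=S$, where $S$ is the finite set of orders of the branch points of $J_{a_k}$.
\end{itemize}
The {\it word} of $c$ is $w(c)=w_1w_2\cdots$, with an extra last letter $\Ra_2$ in the Siegel case. Let $n\le\infty$ be its length.

Suppose that $J_c$ is a dendrite. Let $V^\circ$ be the set of orders of the periodic branch points of $J_b$, with $V^\circ=\emptyset$ if $n=\infty$. Let $m$ be the order of $0$ in $J_c$. Put
$$V=(V^\circ\cup\{m\})\setminus\{2\},\qquad U_k=V\cup\bigcup_{j>k}S(w_j).$$
The letter $w_k$ is {\it essential} if $U_k\ne U_{k-1}$.

\begin{dfn}
The {\it reduced word} $\ol w(c)$ is obtained from $w(c)$ by the following two rules.
\begin{enumerate}
\item If $J_c$ is a dendrite and only finitely many letters are essential, delete all letters after the last essential one (all letters, if none is essential).
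\item Delete a letter $w_j$ whenever the next surviving letter is some $\Pr_S$ with $S(w_j)\subset S$.
\end{enumerate}
The second rule is applied from right to left. It never deletes an essential letter, so it also makes sense for infinite words.
\end{dfn}

\begin{dfn}
The {\it terminal symbol} $\tau(c)$ is $\bigcirc$ if $J_c$ is not a dendrite. It is $V$ if $J_c$ is a dendrite and $\ol w(c)$ is infinite. In the remaining case it is $U_k$, where $w_k$ is the last essential letter ($k=0$ if there is none), with one exception. We call $c$ {\it exceptional} if $1\le n<\infty$, the letter $w_n$ is primitive and essential, and the critical orbit of $f_b$ lands on the fixed point $\beta$. Then $\tau(c)=V^\circ\cup\{\times\}$, where $\times$ is a new symbol.
\end{dfn}

\subsection{Statement of results}

\begin{thm}\label{main}
Two locally connected quadratic Julia sets $J_c$ and $J_{c'}$ are homeomorphic if and only if $\ol w(c)=\ol w(c')$ and $\tau(c)=\tau(c')$.
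\end{thm}

\begin{crr}\label{cor}
If $c$ is a Siegel parameter on the boundary of the hyperbolic component with center $a$, and $J_c$ is locally connected, then $J_c$ is homeomorphic to $J_{a*(-1)}$. Two dendrite Julia sets whose parameters are not tunings are homeomorphic if and only if the same orders occur in both.
\end{crr}

On the real line the invariant collapses.

\begin{thm}\label{real}
The Julia sets $J_c$, for real $c\in(-2,1/4]$ with only repelling cycles, are all homeomorphic to each other. In particular this applies to the Feigenbaum Julia set.
\end{thm}

\begin{rmk}
Let $r$ be the Douady rabbit and let $a$ be a primitive irreducible center with letter $\Pr_{\{3\}}$, such as the Kokopelli. The invariants of $r*(-2)$ and $a*(-2)$ are $(\Ra_3,\{6\})$ and $(\Pr_{\{3\}},\{\times\})$. For $c$ as in Theorem~\ref{real}, the invariant of $a*c$ is $(\Pr_{\{3\}},\{4\})$.

Our homeomorphisms are not required to extend to the plane. We do not determine which pairs $(\ol w,\tau)$ occur, and we say nothing about Julia sets which are not locally connected.
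\end{rmk}

Theorem~\ref{main} occupies Sections 2--6, and Theorem~\ref{real} is proved in Section 7.

\section{Dynamical planes}

\subsection{Preliminaries}

We drop the index $c$ when there is no ambiguity, and refer to \cite{DH1,Mi1} for the general theory. Let $\gamma:\R/\Z\to J$ be the Carath\'eodory loop. The points $\beta=\gamma(0)$ and $-\beta=\gamma(1/2)$ have order $1$. The other fixed point is $\alpha$. The bounded Fatou components are Jordan domains. Their boundaries, which we call {\it circles}, are the only Jordan curves in $J$.

Two points $x,y\in K$ are joined by a unique {\it regulated arc} $[x,y]$, which runs through Fatou components along internal rays. Its part in the closure of a Fatou component that it traverses is a {\it passage}. The components of $J\setminus\{x\}$ are the {\it branches} at $x$. If $x$ is a cut point, each of them is cut off by two external rays landing at $x$. The order of $x$ equals that of $f(x)$, except for $x=0$, where it is twice as large. The {\it spine} is $\Sigma=[\beta,-\beta]$, oriented from $\beta$ to $-\beta$. For $c\neq0$ it contains $-\alpha,0,\alpha$ in this order.

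We shall use the following known results.

\smallskip\noindent
{\bf (F1)} \cite{Th,Mi2} Every branch point is precritical or preperiodic. The first return map permutes cyclically the branches at a periodic branch point. Every cycle of cut points has a point on $[0,c]$.

\smallskip\noindent
{\bf (F2)} \cite{Th,Ke} Let $J$ be a dendrite. Then distinct points have distinct itineraries with respect to the critical point, so every arc contains a precritical point. The point $\alpha$ separates $0$ from $c$, and $c$ does not separate two points of the critical orbit.

\smallskip\noindent
{\bf (F3)} \cite{DH2,Mi3} Let $J$ be a dendrite. Then $c$ is a tuning in each of the following cases.
\begin{itemize}
\item The critical orbit avoids $\alpha$ and, for some $p\ge1$, no iterated preimage of $\alpha$ separates $0$ from $f^p(0)$. (The critical nest of the Yoccoz puzzle is periodic.)
\item No point of the critical orbit is separated from $\alpha$ by $-\alpha$. (The parameter is in a satellite copy of $\M$.)
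\end{itemize}

\smallskip\noindent
{\bf (F4)} \cite{DH2,Ha} Let $a\neq0$ be a center, and let $\Omega_0$ be its Fatou component containing $0$. Give each circle of $J_a$ the internal angles pulled back from $\partial\Omega_0$ by the first iterate that lands there. The cut points on a circle are its points of dyadic angle, and they all have the same order. If $c=a*b$, then $K_c$ is obtained from $K_a$ by replacing each closed bounded Fatou component by a {\it copy} of $K_b$, the point of angle $t$ being replaced by $\gamma_b(t)$. Thus the rest of $K_c$ is attached to a copy at its {\it ports}, the iterated preimages of $\beta$ in $K_b$. The map $f_c$ sends copies onto copies, and the preimage of a copy consists of at most two copies. The critical orbit stays in the copies. No copy contains an iterated preimage of the point $\beta$ of $K_c$.

\smallskip\noindent
{\bf (F5)} \cite[Definition A and Theorem C]{DT} Let $a$ be irreducible with letter $\Pr_S$. The circles of $J_a$ are pairwise disjoint and their points have order at most $2$. Two points of $J_a$ which are not on a common circle are separated by a circle and, for each $s\in S$, by a point of order $s$.

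\smallskip\noindent
{\bf (F6)} \cite{Mi1,Za} If $f$ has a fixed Siegel disk, then $0$ lies on its boundary and the cut points of $J$ are the precritical points. So each cut point has order $2$ and lies on two circles, and the cut points are dense in every circle.

\smallskip
Applying (F4) repeatedly we get copies of $K_{c_k}$ in $K$, the {\it copies of level $k$}. The copy of level $0$ is $K$. In the Siegel case, the copies of the last level $n$ are by definition the closed Fatou components. Thus the copies of level $n$ are closed disks whenever $K$ has interior. A port of a copy lies in no copy of higher level.

Each branch at a point $x$ determines a {\it germ} of regulated arc starting at $x$. The {\it depth} of the germ, or of the branch, is the largest $k\le n$ such that the germ lies in a copy of level $k$. It is $\infty$ if there is no largest one. By (F4), the map $f$ preserves the depth of germs.

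\subsection{Side branches}

The {\it core} of a regulated arc $I$ with endpoints in $J$ is the union of $I\cap J$ and of the circles of the Fatou components which $I$ traverses. A {\it side branch} is a component of the complement in $J$ of the core of $\Sigma$. It is a branch at a point of this core, called its {\it root}. For a cut point $y\in\Sigma$, let $J_y$ be the closure of the branch at $y$ containing $-\beta$. It consists of the core of the {\it tail} $[y,-\beta]$ and of the side branches with root on this core, other than those with root $y$.

\begin{lem}\label{tails}
Let $B$ be a side branch with root $x$. For some $i\ge1$, the point $y=f^i(x)$ is a cut point on $\Sigma$ and $f^i$ maps $\ol B$ homeomorphically onto $J_y$. The germ of $[y,-\beta]$ at $y$ has the same depth as $B$.
\end{lem}

\begin{proof}
The angles of $B$ form an open interval $I$ which contains neither $0$ nor $1/2$. Let $i$ be the least integer with $1/2\in 2^iI$. For $j<i$ the interval $2^jI$ avoids $0$ and $1/2$, and its two boundary rays land together. So its length is less than $1/2$, and $f$ maps the corresponding sector conformally onto the sector of $2^{j+1}I$. Hence $f^i(B)$ is a branch at $y$ which contains $-\beta$ but not $\beta$. The last claim holds because $f$ preserves depth.
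\end{proof}

\subsection{The spine of a factor}

\begin{lem}\label{poles}
If $a\ne0$ is a center, every passage of the spine of $K_a$ joins the points of internal angles $0$ and $1/2$.
\end{lem}

\begin{proof}
Let $T$ be the regulated hull of the critical orbit and of $\beta$. It is forward invariant. It meets the closed Fatou component of the critical value only along the internal ray of angle $0$ (see \cite{DH1}). So $T'=f^{-1}(T)$ meets $\ol\Omega_0$ only along the internal rays of angles $0$ and $1/2$. The set $T'$ is forward invariant and contains the spine. Every other component is sent to $\Omega_0$ by an iterate which preserves internal angles, and the claim follows.
\end{proof}

\begin{lem}\label{chain}
Suppose that $f$ is a rabbit or has a fixed Siegel disk. Then $\Sigma\setminus\{\pm\beta\}$ is a bi-infinite chain of passages. Consecutive passages meet at an iterated preimage of $\alpha$ in the first case, and of $0$ in the second.
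\end{lem}

\begin{proof}
The map $f$ sends $[\beta,-\alpha]$ homeomorphically onto $[\beta,\alpha]=[\beta,-\alpha]\cup[-\alpha,\alpha]$. The successive preimages of $[-\alpha,\alpha]$ in this arc are therefore adjacent, and they converge to a fixed point, which must be $\beta$. For a rabbit, $[-\alpha,\alpha]$ is a passage. In the Siegel case it consists of two internal rays meeting at $0$. The other half of $\Sigma$ is obtained by the symmetry $z\mapsto -z$.
\end{proof}

\begin{lem}\label{mixing}
Suppose that $J$ is a dendrite and that $c$ is not a tuning. If $s$ is the order of a periodic branch point, then every arc of $J$ contains a point of order $s$ which is not precritical.
\end{lem}

\begin{proof}
We first show that every arc $I$ contains an iterated preimage of $\alpha$. By (F2), $I$ contains infinitely many precritical points, so $0\in f^i(I)\cap f^j(I)$ for some $i<j$. The connected set $f^j(I)$ contains $0$ and $f^{j-i}(0)$. If it contained no iterated preimage of $\alpha$, then $c$ would be a tuning by (F3).

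Take a short subarc of $I$ starting at such a preimage. It is eventually mapped onto arcs starting at $\alpha$, and by (F2) one of these reaches $0$. Stopping at the first such time, we find a subarc of $I$ which an iterate maps homeomorphically onto $[\alpha,0]$, the orbits of its interior points avoiding $0$ on the way. So we may assume that $I=[\alpha,0]$.

Let $j\ge1$ and let $z$ be an interior point of $[\alpha,f^j(0)]$. It has a preimage in the interior of $[\alpha,f^{j-1}(0)]$. This preimage is not $0$, since $z\ne c$ by (F2). By induction, if $z$ is not precritical, then $I$ contains a point of the same order which is not precritical.

It remains to find such a point $z$ of order $s$, for some $j\ge0$. A cycle of branch points other than $\alpha$ meets $[0,c]=[\alpha,0]\cup[\alpha,c]$ by (F1). For the fixed point $\alpha$ we take $z=-\alpha$, which is possible by (F3).
\end{proof}

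\section{Patterns}

\subsection{Patterns on an arc}

A {\it subdivision} of an oriented compact arc $A$ consists of a family of compact subarcs, the {\it cells}, and of a countable set of labelled interior points, the {\it nodes}.
\begin{itemize}
\item It has {\it type $\Ra_q$} if the nodes form an increasing sequence $(x_j)_{j\in\Z}$ converging to the two ends of $A$, all labels are $q$, and the cells are the arcs $[x_j,x_{j+1}]$.
\item It has {\it type $\Pr_S$} if the cells are pairwise disjoint, lie in the interior of $A$ and have dense union; the nodes lie outside the cells and have labels in $S$; and every subarc not contained in a cell has nodes with all the labels of $S$ in its interior.
\end{itemize}

\begin{dfn}
Let $w$ be a word of length $n\le\infty$, and let $\tau$ be a set of labels or $\bigcirc$. A {\it pattern of type $(w,\tau)$} on $A$ consists of the following data. The arc $A$ is the cell of level $0$. For finite $k$ with $1\le k\le n$, each cell of level $k-1$ has a subdivision of type $w_k$, which gives the cells and nodes of level $k$. There is also a countable set of {\it last nodes}, with labels in $\tau$, which is empty if $\tau=\bigcirc$.
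\begin{itemize}
\item If $n<\infty$, the last nodes are interior to the cells of level $n$, and each label is dense in each of these cells.
\item If $n=\infty$, every nested sequence of cells shrinks to a point and $\tau$ has at most one element. Each last node lies in cells of all levels, and the last nodes are dense if $\tau\ne\emptyset$.
\end{itemize}
A subarc is {\it $k$-small} if it lies in a cell of level $k$. The {\it depth} of a tail of $A$ is the largest $k$, possibly $\infty$, such that the tail begins with a $k$-small arc.
\end{dfn}

The ends of a cell lie in no cell of higher level. Near each end, a cell of level $k<n$ contains infinitely many cells of level $k+1$. For a subarc $\sigma$, let $O(\sigma)$ be the set of labels other than $2$ in its interior. If $\tau\ne\bigcirc$, put $U_k=\tau\cup\bigcup_{j>k}S(w_j)$. In both sets we read $\times$ as $4$.

\begin{lem}\label{orders}
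If $\sigma$ is not $k$-small, then its interior contains an end of a cell of level $k$, and nodes of level $k$ with all the labels of $S(w_k)$. If moreover $\sigma$ is $(k-1)$-small and $\tau\neq\bigcirc$, then $O(\sigma)=U_{k-1}$. If $n<\infty$, $\tau\neq\bigcirc$ and $\sigma$ is $n$-small, then $O(\sigma)=U_n$.
\end{lem}

\begin{proof}
The cells of level $k$ have dense union. So $\sigma$ overlaps one of them, and has one of its ends in its interior. For $w_k=\Ra_q$ this end is a node. For $w_k=\Pr_S$ we apply the definition in the cell of level $k-1$ around this end. Any neighborhood of an end of a cell of level $k$ contains all the labels of $U_k$. The formulas for $O(\sigma)$ follow.
\end{proof}

An {\it isomorphism} of patterns, or of tails, is an increasing homeomorphism preserving cells, nodes, levels and labels. For tails we disregard the initial point.

\begin{lem}\label{homog}
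Two patterns of the same type are isomorphic. Two tails of the same depth in such patterns are isomorphic, provided, when $\tau=\bigcirc$, that they do not start inside a cell of level $n$.
\end{lem}

\begin{proof}
Between two subdivisions of the same type there is an increasing bijection of the cells and nodes which preserves labels, and which sends a prescribed cell to a prescribed cell. For $\Ra_q$ it is a shift of indices. For $\Pr_S$ it is given by Cantor's back-and-forth argument, since every gap between cells or nodes contains cells, and nodes with every label. We match the cells in this way, level after level.

If $n<\infty$, the back-and-forth argument also gives homeomorphisms between matched cells of level $n$ which preserve the last nodes and their labels. If $n=\infty$, the ends of cells are dense. In both cases we get an increasing bijection between dense subsets, and it extends to a homeomorphism $h$.

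For $n=\infty$ we must also match the last nodes, if there are any. Enumerate them in both arcs. When two cells have been matched, we match the subcells which contain their first last nodes. These two nodes remain first in all smaller cells containing them, so they correspond under $h$. Since nested cells shrink, every last node is the first one in some cell. Hence $h$ induces a bijection of the last nodes.

Now consider a tail of depth $\delta$ starting at $y$. For finite $k\le\delta$ let $A_k$ be the cell of level $k$ in which it begins. For $k\ge1$ let $\rho_k$ be the part of $A_{k-1}$ after $A_k$. If $w_k=\Ra_q$, then $\rho_k$ is a one-sided infinite chain of cells of level $k$. If $w_k=\Pr_S$, then $\rho_k$ has a subdivision of type $\Pr_S$. By the first part, the type of $\rho_k$ depends only on $k$.

If $\delta=\infty$, the tail is the union of $y$ and of the arcs $\rho_k$. Otherwise there is also an initial part, from $y$ to the end of $A_\delta$. When $\delta<n$, this part is all of $A_\delta$ if $w_{\delta+1}$ is a rabbit letter, and it has a subdivision of type $w_{\delta+1}$ if this letter is primitive. When $\delta=n$, it is an arc in which every label of $\tau$ is dense, or a whole cell if $\tau=\bigcirc$. In all cases its type depends only on $\delta$.
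\end{proof}

\subsection{The pattern of the spine}

The {\it cells of level $k$} of $\Sigma$ are the spines of those copies of level $k$ which $\Sigma$ traverses. When $K$ has interior, the cells of level $n$ are the passages.

\begin{prop}\label{pattern}
These cells define a pattern on $\Sigma$, of type $(w(c),V)$ if $J$ is a dendrite and $(w(c),\bigcirc)$ otherwise. It has the following properties.
\begin{enumerate}
\item Every branch point of $J$ on $\Sigma$ is a node. The label of a node is its order.
\item All branches at a node of level $k$ have depth $k$ if $w_k$ is a rabbit letter, and depth $k-1$ if $w_k$ is primitive. All branches at a last node have depth $n$, except as in {\rm(3)}.
\item Suppose that $J$ is a dendrite, $1\le n<\infty$, $w_n$ is primitive and the critical orbit of $f_b$ lands on $\beta$. Then we call the precritical points {\em crosses}. They have order $4$. A cross on $\Sigma$ has two side branches, both of depth $n-1$. The other last nodes have their orders in $V^\circ$. The crosses are dense in each cell of level $n$, and so are the other last nodes of each order in $V^\circ$.
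\item Suppose that $K$ has interior and $n\ge1$. On each circle of the core of $\Sigma$ the cut points form a countable dense set. Each of them, other than the two on $\Sigma$, is the root of $q-1$ side branches of depth $n$ if $w_n=\Ra_q$, and of one side branch of depth $n-1$ if $w_n$ is primitive.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{poles} and (F4), $\Sigma$ is obtained from the spine of $K_{a_1}$ by replacing each passage with the spine of a copy of level $1$. By Lemma~\ref{chain} or (F5), this is a subdivision of type $w_1$.

In the primitive case the nodes lie outside the copies. So they keep their order and their branches have depth $0$. The ends of the cells have order $2$. In the rabbit case the nodes are mapped to $\alpha$ without meeting $0$, as in the proof of Lemma~\ref{chain}, and $\alpha$ is the point $\beta$ of exactly $q$ copies. So the nodes have order $q$ and their branches have depth $1$.

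The same argument applies inside a copy of $K_{c_{k-1}}$, using Lemma~\ref{chain} and (F6) for the last step of the Siegel case. The critical orbit of $f_{c_{k-1}}$ avoids $\beta$. So the ports have order $1$ in this copy and are not interior to its spine. Interior points of this spine therefore have the same germs in the copy as in $K$. This gives the claims about nodes of finite level. Statement (4) follows from (F4), (F5) and (F6).

Let $J$ be a dendrite and $n<\infty$. By (F1), (F2) and Lemma~\ref{mixing}, the branch points of $J_b$ which are not precritical have their orders in $V^\circ$, each of these orders is dense in the spine of $J_b$, and so are the precritical points. The latter all have order $m$ in $J$. An interior point of a cell of level $n$ can be a port only if it is precritical and the critical orbit of $f_b$ lands on $\beta$. In that case, for $n\ge1$, it is mapped through $0$ to a periodic point $z$ which is the point $\beta$ of a copy of level $n$. If $w_n$ is a rabbit letter, all branches at $z$ have depth $n$. If $w_n$ is primitive, $z$ has one branch of depth $n$ and one of depth $n-1$. Since $f$ preserves depth, this proves (2) and (3).

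Finally let $n=\infty$. The periods $p_k$ of the periodic copies of level $k$ tend to infinity. A point lying in copies of all levels is never a port. So it lies in only one copy of each level, and all its branches have depth $\infty$. It cannot be preperiodic, because the eventual period would be a multiple of every $p_k$. By (F1), it is a branch point only if it is precritical. Applying this to $c$ gives $m\in\{2,4\}$. The precritical points lie in copies of all levels and are dense in $\Sigma$ by (F2).

It remains to see that no arc $I$ lies in copies of all levels. By (F2) we would have $0\in f^i(I)\cap f^j(I)$ for some $i<j$. Then every $p_k$ would divide $j-i$, which is absurd.
\end{proof}

We now keep only the copies of level $0$ and those whose level is the index of a surviving letter. We renumber the levels consecutively, and measure depth with respect to them.

\begin{prop}\label{reduced}
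With these levels, $\Sigma$ carries a pattern of type $(\ol w(c),\tau(c))$. If $c$ is not exceptional, properties {\rm(1)}, {\rm(2)} and {\rm(4)} of Proposition~\ref{pattern} hold without exception. If $c$ is exceptional, then {\rm(1)}, {\rm(2)} and {\rm(3)} hold, except that the crosses are labelled $\times$.
\end{prop}

\begin{proof}
We use the original numbering. Suppose that the first rule applies, and let $w_k$ be the last essential letter. Then $U_j=U_k$ for all $j\ge k$. By Lemma~\ref{orders}, every element of $U_k$ is dense in every cell of level $k$. We declare all branch points interior to these cells to be last nodes. Their branches have depth at least $k$, unless they are crosses and $k=n$. This is the exceptional case, for which we use (3).

Next let $i<k$ be consecutive surviving levels with $k>i+1$. Then $w_k=\Pr_S$, and $S(w_j)\subset S$ for $i<j<k$. In a cell of level $i$, take as cells those of level $k$, and as nodes all branch points of levels $i+1,\dots,k$. These cells are disjoint, interior, and have dense union. The nodes lie outside them and have orders in $S$. By Lemma~\ref{orders} we obtain a subdivision of type $\Pr_S$. By (2), every branch at these nodes has a depth in $\{i,\dots,k-1\}$, which now counts as depth $i$. The branches of depth $n-1$ in (3) and (4) are treated in the same way.
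\end{proof}

From now on levels and depths refer to this reduced pattern. We write $w=\ol w(c)$ and $\tau=\tau(c)$, and $n$ denotes the length of $w$. We speak of crosses only when $c$ is exceptional. The sets $U_k$ and the essential letters are unchanged at the surviving levels. In particular, for a dendrite every letter of $w$ is essential or is followed by an essential letter.

\section{Construction of the homeomorphisms}

The side branches are the branches of {\it generation $1$}. Suppose that $B$ is a branch of generation $j$, and that an iterate $\phi_B$ of $f$ maps $\ol B$ homeomorphically onto some $J_y$. The {\it rib} of $B$ is the regulated arc corresponding to $[y,-\beta]$. The preimages under $\phi_B$ of the side branches contained in $J_y$ are the branches of generation $j+1$ in $B$. By Lemma~\ref{tails} the construction can be repeated for each of them.

Let $X_j$ be the union of the cores of $\Sigma$ and of all ribs of generation at most $j$. The components of $J\setminus X_j$ are the branches of generation $j+1$.

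\begin{lem}\label{shrink}
For each $j$ and $\varepsilon>0$, only finitely many branches of generation $j$ have diameter greater than $\varepsilon$. For large $j$ there are none. Every cut point belongs to some $X_j$.
\end{lem}

\begin{proof}
The branches of generation $j$ have disjoint intervals of angles. These intervals are shorter than $2^{-j}$, since $\phi_B$ is an iterate of order at least $j$. The first two claims follow from the uniform continuity of $\gamma$. A point outside all the $X_j$ lies in branches of every generation, so it has only one angle.
\end{proof}

\begin{prop}\label{suff}
If $c$ and $c'$ have the same reduced word and the same terminal symbol, then $J_c$ and $J_{c'}$ are homeomorphic.
\end{prop}

\begin{proof}
We mark the objects of $c'$ with a prime. If $\tau=\bigcirc$ and $n=0$, both sets are Jordan curves, so we exclude this case. By Proposition~\ref{reduced} and Lemma~\ref{homog} there is an isomorphism $\Sigma\to\Sigma'$.

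It induces a homeomorphism $h_0:X_0\to X_0'$ as follows. For a dendrite there is nothing to add. Otherwise, on each circle we choose a homeomorphism onto the corresponding circle which agrees with the isomorphism at the two points of the spine and which maps cut points onto cut points. This is possible by property (4). The resulting map is continuous because the diameters of the circles tend to $0$.

By properties (1)--(4), the points $x$ and $h_0(x)$ are roots of the same number of side branches, all of the same depth. Choose a bijection $B\mapsto B'$ between the side branches which is compatible with $h_0$ on the roots.

By Lemma~\ref{tails}, $\ol B$ and $\ol{B'}$ are identified with sets $J_y$ and $J'_{y'}$ whose tails have the same depth. These tails are isomorphic by Lemma~\ref{homog}. As above, we obtain a homeomorphism between the cores of the two ribs, and a matching of the branches of the next generation which respects roots and depths. Continuing, we get bijections $h_j:X_j\to X_j'$, each extending the previous one. They are homeomorphisms, because by Lemma~\ref{shrink} the pieces added at each step have diameters tending to $0$ on both sides.

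Let $r_j:J\to X_j$ be the retraction which sends each branch of generation $j+1$ to its root. It is continuous for the same reason. For $i>j$, the points $h_i(r_i(x))$ and $h_j(r_j(x))$ are equal or lie in the closure of one branch of generation $j+1$ of $J'$. Hence $h_j\circ r_j$ converges uniformly to a continuous map $h:J\to J'$ which extends every $h_j$. In the same way the inverses of the $h_j$ extend to a continuous map $J'\to J$. The two maps are inverse to each other on the dense sets $\bigcup X_j$ and $\bigcup X_j'$. So $h$ is a homeomorphism.
\end{proof}

\section{Recovering the invariant}

A homeomorphism need not preserve the spine, so we first compare arbitrary arcs with $\Sigma$. A {\it segment} is a regulated arc joining two distinct cut points $x,y$. Its points in $J$ are $x$, $y$ and the points separating $x$ from $y$. Its passages correspond to the circles containing two of these points. A homeomorphism between Julia sets therefore induces a correspondence between segments which preserves passages and orders.

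\begin{lem}\label{segments}
Every segment can be identified with a subarc of $\Sigma$ by a homeomorphism which preserves passages and orders, except that finitely many crosses may be sent to points of order $2$.
\end{lem}

\begin{proof}
Call {\it tips} the points $\pm\beta$ and the far ends of the ribs. By Lemma~\ref{shrink} every cut point lies in some $X_j$, so each of its branches contains a tip. It is therefore enough to identify an arc $L$ joining two tips with $\Sigma$.

We claim that an arc from the root of a branch $B$, of some generation, to a tip in $B$ can be identified with a tail of $\Sigma$ having the depth of $B$. This is true for the rib. Any other such arc follows the rib and then leaves it through a branch $B_1$ of the next generation. By induction on the generation of the tip, its part in $B_1$ is a tail with the depth of $B_1$. There are two cases.
\begin{itemize}
\item The root of $B_1$ is a node other than a cross. By (2), the abandoned part of the rib is a tail of the same depth as $B_1$. By Lemma~\ref{homog} we may substitute one for the other.
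\item The root of $B_1$ is a cross, or lies on a circle off the rib. Then the arc has just run through a passage, or through a part of a cell of level $n$, and we identify this piece with the corresponding piece of the rib up to the end of that cell. By (3) or (4), the rest of the rib is a tail of the same depth as $B_1$, and we substitute again.
\end{itemize}
This proves the claim.

Among the spine and the ribs, take the one of least generation whose core meets $L$, and identify it with $\Sigma$ or with a tail of $\Sigma$. We perform the above substitution at both ends of $L$. For the initial end we use the symmetry $z\mapsto-z$, which reverses $\Sigma$ and preserves its pattern. This identifies $L$ with $\Sigma$, unless $L$ meets the core in a single point $x$ which is a cross or lies on a circle off the spine. In the second case $w_n$ is a rabbit letter, $L$ consists of two tails of depth $n$, and we send $x$ to a node of level $n$. If $x$ is a cross, $L$ consists of two tails of depth $n-1$. We then send $x$ to a point of order $2$ which is interior to a cell of level $n-1$ and lies in no cell of level $n$.
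\end{proof}

We call a segment {\it $k$-small} if it is identified with a $k$-small arc, and we write $\mathcal S_k$ for the class of these segments. The next two lemmas describe $\mathcal S_k$ in topological terms. In particular it does not depend on the identifications. For a segment $\sigma$ in a dendrite, $O(\sigma)$ is the set of orders of the branch points in its interior. The crosses cause no discrepancy here, since in the exceptional case every arc contains points of order $4$.

\begin{lem}\label{start}
If $\tau=\bigcirc$ and $n\geq1$, then $\mathcal S_n$ consists of the segments with both endpoints on one circle. If $J$ is a dendrite, then the sets $O(\sigma)$ are exactly the sets $U_k$, and for every essential letter $w_k$,
$$\mathcal S_k=\{\sigma\mid O(\sigma)\subset U_k\}.$$
If moreover $n<\infty$, the crosses are the branch points at which some branches, but not all, begin with a segment of $\mathcal S_n$.
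\end{lem}

\begin{proof}
The first claim is clear. The second follows from Lemmas~\ref{orders} and~\ref{segments}, because a segment which is not $k$-small has $O(\sigma)\supset U_{k-1}$. Every branch point lies on the spine or is carried to it by a local homeomorphism $\phi_B$. So the last claim follows from (2) and (3).
\end{proof}

\begin{lem}\label{descent}
Let $1\le k\le n$ be finite. The letter $w_k$ and the class $\mathcal S_{k-1}$ are determined by $\mathcal S_k$, the orders of points and the set of crosses, by a rule which does not depend on $k$ or $c$.
\end{lem}

\begin{proof}
Two cells of level $k$ can touch only if $w_k$ is a rabbit letter. So $w_k=\Ra_q$ if and only if some segment outside $\mathcal S_k$ is the union of two segments of $\mathcal S_k$ meeting at a point of order $q$. In this case, $\sigma\in\mathcal S_{k-1}$ if and only if every segment in the interior of $\sigma$ is a finite union of segments of $\mathcal S_k$. The condition is clearly necessary. If $\sigma\notin\mathcal S_{k-1}$, then by Lemma~\ref{orders} its interior contains an end of a cell of level $k-1$. Cells of level $k$ accumulate there, so the condition fails.

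Otherwise $w_k=\Pr_S$. For a segment $\sigma\notin\mathcal S_k$, consider its interior branch points which are not crosses and are not interior to a subsegment belonging to $\mathcal S_k$. Let $E(\sigma)$ be the set of their orders. These points are the branch points of level at most $k$. By Lemma~\ref{orders}, we have $E(\sigma)\supset S$, with equality if $\sigma\in\mathcal S_{k-1}$. So $S$ is the smallest of the sets $E(\sigma)$.

If $\sigma\notin\mathcal S_{k-1}$, then $k\ge2$ and $E(\sigma)\supset S(w_{k-1})$. As the word is reduced, $S(w_{k-1})\not\subset S$. Hence $\mathcal S_{k-1}$ consists of $\mathcal S_k$ and of the segments with $E(\sigma)=S$.
\end{proof}

\begin{prop}\label{nec}
If $J_c$ and $J_{c'}$ are homeomorphic, then $c$ and $c'$ have the same reduced word and the same terminal symbol.
\end{prop}

\begin{proof}
Suppose that a homeomorphism $h$ preserves the crosses and carries $\mathcal S_k$ onto $\mathcal S'_{k'}$. We apply Lemma~\ref{descent} repeatedly. The process stops when the class contains all segments, and this happens exactly at level $0$. So $k=k'$, and the two reduced words have the same first $k$ letters.

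The map $h$ preserves circles. If there are any, then either both sets are Jordan curves, or $h$ carries $\mathcal S_n$ onto $\mathcal S'_{n'}$ by Lemma~\ref{start}. In both cases the words agree and $\tau=\tau'=\bigcirc$.

Let now both sets be dendrites. By Lemma~\ref{start}, the families $\{U_k\}$ and $\{U'_k\}$ coincide. If they have a single element, then both words are empty and $\tau=U_0=\tau'$. Otherwise, every element other than the largest one equals $U_k=U'_{k'}$ for some essential letters $w_k$ and $w'_{k'}$. Then $h$ carries $\mathcal S_k$ onto $\mathcal S'_{k'}$. Crosses occur only when the family is finite, and then $h$ preserves them by Lemma~\ref{start}. So the words agree up to each essential letter, and hence they are equal.

If $n<\infty$, then $\tau$ consists of the orders of the branch points, other than crosses, which are interior to a segment of $\mathcal S_n$, together with $\times$ if there are crosses. If $n=\infty$, then $\tau=\{4\}$ if some branch at some branch point begins with a segment of $\mathcal S_k$ for every $k$, and $\tau=\emptyset$ otherwise. In both cases $\tau=\tau'$.
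\end{proof}

\section{Proof of the main theorem}

We recall the statement.

\begin{thmnn}[\ref{main}]
Two locally connected quadratic Julia sets $J_c$ and $J_{c'}$ are homeomorphic if and only if $\ol w(c)=\ol w(c')$ and $\tau(c)=\tau(c')$.
\end{thmnn}

\begin{proof}
The condition is sufficient by Proposition~\ref{suff} and necessary by Proposition~\ref{nec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The center $-1$ has the letter $\Ra_2$. So the Siegel parameter $c$ and the center $a*(-1)$ both have the word $w(a)\Ra_2$ and the terminal symbol $\bigcirc$. If $J_c$ is a dendrite and $c$ is not a tuning, its word is empty and $\tau(c)=V$. By (F1), $V$ is the set of orders of the branch points of $J_c$.
\end{proof}

\section{Real parameters}

\begin{proof}[Proof of Theorem~\ref{real}]
The Julia set is locally connected by \cite{LS}, and it is a dendrite since all cycles are repelling. Its spine is the real interval $[-\beta,\beta]$.

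By (F1), a cycle of branch points would meet the real interval $[c,0]$, and the first return map would permute cyclically the branches at each of its points. This is impossible, since the two real directions form an invariant pair. So every branch point is precritical.

The critical value is not precritical, and it is interior to the spine because $c\ne-2$. It therefore has order $2$, and all branch points have order $4$. Hence $V=\{4\}$. The nodes of finite level are not precritical, so $S(w_k)=\emptyset$ for every $k$. No letter is essential, the reduced word is empty and $\tau(c)=\{4\}$. Theorem~\ref{main} concludes the proof.
\end{proof}

\end{document}
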